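# Bartnik mass minimizers in all dimensions, and the case of zero mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang and Lee proved that a Bartnik mass minimizer of class $C^5\times C^4$ and dimension at most seven lies in a null dust spacetime with a Killing field. We prove this in every dimension, for $C^{2,\alpha}\times C^{1,\alpha}$ data, with a causal Killing field. Without a spin assumption, we show that a minimizer of zero mass and the region it extends both lie in pp-waves, and in Minkowski space when $n=3,4$. We also characterize improvability of the dominant energy scalar exactly.

## 1. Introduction

### Setting

We follow [HL]. Manifolds are connected and have dimension $n\ge3$. Data $(g,k)$ are $C^{2,\alpha}\times C^{1,\alpha}$ up to the boundary. Let $\pi=k-(\operatorname{tr}k)g$, viewed as a contravariant tensor, and put
$$\mu=\tfrac12\big(R_g+(\operatorname{tr}k)^2-|k|^2\big),\qquad J=\operatorname{div}\pi,\qquad \sigma=2(\mu-|J|).$$
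The dominant energy condition (DEC) is $\sigma\ge0$. *Asymptotically flat* means that there is one end, that $\mu,J\in L^1$, and that $(g-\delta,k)\in C^{2,\alpha}_{-q}\times C^{1,\alpha}_{-1-q}$ with $\frac{n-2}2<q<n-2$. The mass is $\sqrt{E^2-|P|^2}$ if $E\ge|P|$, and $-\infty$ otherwise.

A hypersurface with outward normal $\nu$ has second fundamental form $A=\nabla\nu$, mean curvature $H$ and expansion $\theta=H+\operatorname{tr}k^\top$. A *MOTS* is a $C^2$ hypersurface with $\theta=0$; it is then as smooth as the data allow. An *outer embedded boundary* is a closed immersed hypersurface $\partial U$, where $U\subset\operatorname{Int}M$ is open and connected and contains the end. Its sheets may touch only from the side away from $U$.

Let $\Omega_0$ be a compact DEC data set with boundary $\Sigma$. An *extension* is an asymptotically flat DEC data set $(M,g,k)$ with $\partial M=\Sigma$ that induces the same metric $\gamma$, the same $H$ and the same $\pi(\nu,\cdot)$ on $\Sigma$. It is *admissible* if no outer embedded boundary other than $\partial M$ is a MOTS. A *Bartnik minimizer* is an admissible extension of least mass.

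The *Killing development* [BC] of a pair $Y=(f,X)$ with $f>0$ is
$$\mathbf g=-f^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt),\qquad \mathbf Y=\partial_t=f\mathbf n+X. \tag{1}$$
We write $\eta=f^2-|X|^2=-\mathbf g(\mathbf Y,\mathbf Y)$.

### Previous results

- Huang and Lee [HL, Theorem 10] treat minimizers of class $C^5\times C^4$ with $n\le7$ and $E\ge|P|$. These lie in null dust spacetimes with a Killing field, and are vacuum near infinity if $E>|P|$. The restriction $n\le7$ comes from the regularity theory of MOTS, which is used to show that admissibility is an open condition.
- Hirsch and Huang [HH] show that the Killing field is causal. They assume $C^5\times C^4$ regularity and minimality among *all* nearby DEC data with the same boundary data. To apply their argument to a Bartnik minimizer one again needs openness. Their further assertion for $E>|P|$ is discussed below.
- Complete zero-mass data without boundary or corners lie in pp-waves: see [HZ] for spin manifolds and [HH, Theorem 5] in general.
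- An extension meets $\Omega_0$ in a corner. With corners, Jang and Wood [JW] prove $E\ge|P|$ in all dimensions. Minkowski rigidity is known in dimension three under further hypotheses [T], and for spin manifolds with $q>n-3$ and additional decay [KKL].

### New results

**Theorem A.** *Let $(M,g,k)$ be a Bartnik minimizer with $E\ge|P|$, in any dimension $n\ge3$. There is a $C^{2,\alpha}$ pair $Y$ with $f\ge|X|$, and $f>0$ on $\operatorname{Int}M$, such that $(\operatorname{Int}M,g,k)$ is the slice $t=0$ of (1) and*
$$G_{\mathbf g}=\mu f^{-2}\,\mathbf Y\otimes\mathbf Y,\qquad \mu=|J|,\qquad \mu\eta=0. \tag{2}$$
*If $E>|P|$, then $Y\to(1,-P/E)$ at infinity, the set $Z=\{\eta=0\}\subset M$ is compact, and every component of $Z$ meets $\partial M$. Off $\mathbb R\times Z$ the spacetime is vacuum and $\mathbf Y$ is timelike.*

This contains every conclusion of [HL, Theorem 10], without the dimension restriction or the extra regularity. The proof uses no geometric measure theory.

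**Theorem B.** *Let $M$ be any extension of $\Omega_0$, and let $\hat M=\Omega_0\cup_\Sigma M$. Then $E\ge|P|$. If $E=|P|$, the following hold.*

1. *$\hat M$ is homeomorphic to $\mathbb R^n$. It carries a Lipschitz pair $Y$ whose Killing development, on each side of $\Sigma$, contains the data, satisfies (2) and is a pp-wave. That is, $\mathbf Y$ is null and parallel, and the leaves of $X^\perp$ are flat. Each leaf in $\hat M$ is isometric to $\mathbb R^{n-1}$.*
2. *If $q>n-3$, which is automatic for $n=3,4$, then $E=0$.*
3. *If $E=0$, then $\hat M$ is an entire spacelike graph in Minkowski space, with the given data on each side of $\Sigma$.*

The new part is the equality case. It shows that Bartnik's stationary conjecture holds for zero mass when $n=3,4$. His strict positivity conjecture also holds in those dimensions whenever a minimizer exists. For $n\ge5$, pp-waves give zero-mass counterexamples [HL, HZ], and Theorem B shows that there are no others.

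Theorem B alone uses the positive mass theorem:

> **(PMT)** Asymptotically flat DEC data without boundary have $E\ge|P|$.

This is [EHLS] for $n\le7$, and [HKLZ, Theorem 1.2], building on [BW], for all $n$. The extra decay assumed in those papers is removed by the density theorem [LLU, Theorem 1.1]. We apply (PMT) only to data with $\mu>|J|$ everywhere, which can first be smoothed.

The operator $L$ in the next theorem is defined in §2, and improvability is recalled in §6.

**Theorem C.** *The dominant energy scalar of a compact data set $\Omega$ with boundary fails to be improvable if and only if $\operatorname{Int}\Omega$ carries a nonzero pair with*
$$L^*Y=0,\qquad fJ+|J|X=0,\qquad f\ge|X|. \tag{3}$$
*Every such pair has $f>0$.*

Huang and Lee [HL, Theorem 5] obtain the first two conditions as necessary ones, for $C^5\times C^4$ data. Since $f>0$, their Theorem 6 now applies to all non-improvable $C^3\times C^2$ data, with no hypothesis on local symmetries. Such data have constant $\sigma$ and lie in a null perfect fluid spacetime with a causal Killing field.

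### What is not proved

For $E>|P|$, [HH, Theorem 7] asserts under its hypotheses that $\mathbf Y$ is timelike throughout $\operatorname{Int}M$. The proof uses a local strong maximum principle for $\eta$, [HH, Theorem 4]. The example in §7 shows that this principle is false as stated, so I do not use it. I do not decide whether $Z$ can meet the interior of a minimizer of positive mass.

## 2. Causal multipliers

For a variation $v=(h,w)$, let $\mu_v,J_v$ be the densities of $(g+h,\pi+w)$. Put
$$\Psi(v)=\big(\mu_v,\,(I+g^{-1}h)^{1/2}J_v\big),\qquad \ell(a,b)=a-|b|_g .$$
The varied data have $\sigma=2\ell(\Psi(v))$. The function $\ell$ is superadditive and positively homogeneous. For small $t$,
$$\Psi(tv)=\Psi_0+tLv+t^2\mathcal R,\qquad \Psi_0=(\mu,J),$$
$$|\mathcal R|\le C\big(|h||\nabla^2h|+|\nabla h|^2+|h||\nabla w|+|w|^2+(|\mathrm{Rm}|+|\nabla\pi|+|\pi|^2)|h|^2\big).$$
Up to a factor $2$ in its first component, $L$ is the linearized modified constraint operator of Corvino and Huang [CH]. Accordingly our $f$ is twice that of [HL]. We use the pairing $Y\cdot(a,b)=fa+\langle X,b\rangle$.

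By [HL, Lemma 3.2], the equation $L^*Y=0$ implies
$$\begin{gathered}\mathcal L_Xg=-2fk,\qquad \nabla^2f=(\mathrm{Rm}+k*k)*f+\nabla k*X+k*\nabla X,\\ \nabla_a\nabla_bX_c=-\nabla_a(fk_{bc})-\nabla_b(fk_{ac})+\nabla_c(fk_{ab})+\mathrm{Rm}*X.\end{gathered}\tag{4}$$

**Lemma 1.** *On a connected open subset of the interior, a measure solving $L^*Y=0$ is $C^{2,\alpha}_{\rm loc}$. Along a path of length $d$, the quantity $N=|Y|+|\nabla Y|$ changes by a factor at most $e^{Cd}$. If $Y\ne0$ and $f\ge|X|$, then $f>0$. If moreover the set contains the end, then $Y=Y_\infty+O_2(r^{-q})$, where $Y_\infty\neq0$ determines $Y$.*

*Proof.* In coordinates, (4) reads $\partial_i\partial_jY=\partial_l(a^l_{ij}Y)+b_{ij}Y$ with $a\in C^{1,\alpha}$ and $b\in C^{0,\alpha}$. Take the Euclidean trace. Elliptic estimates give $Y\in L^p_{\rm loc}$ for $p<n/(n-1)$, and then by iteration $Y\in W^{2,p}_{\rm loc}$ for all $p$. The equation now gives $C^{2,\alpha}_{\rm loc}$, and Grönwall's inequality gives the bound on $N$.

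If $f\ge|X|$ and $f(p)=0$, then $Y=O(|x-p|^2)$. So $N(p)=0$ and $Y=0$.

In the end, $|\partial^2Y|\le C(r^{-1-q}|\partial Y|+r^{-2-q}|Y|)$. Integration along rays ([BC, Proposition 2.1], [HL, Lemma 6.9]) shows that $Y$ is linear up to $o(r)$. It also shows that if the linear part vanishes, then $Y=Y_\infty+O_2(r^{-q})$, and that $Y_\infty=0$ then forces $Y=0$. The inequality $f\ge|X|$ excludes a linear part. ∎

Hence solutions form a finite-dimensional space, and they extend in $C^{2,\alpha}$ to Lipschitz boundaries.

For DEC data, a *multiplier* is a nonzero pair with
$$L^*Y=0,\qquad f\ge|X|,\qquad f\mu+\langle X,J\rangle=0.$$
Equality in Cauchy–Schwarz gives $\mu=|J|$, $\mu\eta=0$ and $J=-\mu X/f$. By (4), the slices of (1) have second fundamental form $k$. The pointwise computation in the proof of [HL, Proposition 6.3] gives
$$G_{ij}=-\big(\mu+f^{-1}\langle X,J\rangle\big)g_{ij}-\tfrac1{2f}(X_iJ_j+X_jJ_i).$$
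Together with the constraint equations, this shows that **every multiplier satisfies (2)**. In particular $\mathrm{Ric}_{\mathbf g}=G_{\mathbf g}\ge0$ and $\mathrm{Ric}_{\mathbf g}(\mathbf Y,\cdot)=0$.

We produce multipliers by a Farkas-type alternative.

**Lemma 2.** *Let $O$ be a manifold, possibly disconnected or with boundary, and $\mathcal V$ a Euclidean vector bundle over it. Let $\xi$ be a continuous section of $\mathbb R\oplus\mathcal V$ with $\ell(\xi)>0$ outside a compact set. Let $\mathcal K$ be a convex cone of compactly supported continuous sections. Then one of the following holds.*

(i) *Some $\zeta\in\mathcal K$ has $\ell(\xi+\zeta)>0$ everywhere.*

(ii) *There is a nonzero Radon measure $Y=(f,X)$ with $f\ge|X|$, with $Y\le0$ on $\mathcal K$, and with $\int\xi\cdot dY\le0$.*

*Proof.* The set $\mathcal G=\{\zeta\in C_c:\ell(\xi+\zeta)>0\}$ is convex and algebraically open. It contains $\chi\,((\epsilon,0)-\xi)$ for every $\epsilon>0$ and every cutoff $0\le\chi\le1$ equal to $1$ on $\{\ell(\xi)\le0\}$.

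If (i) fails, Hahn–Banach gives a nonzero linear functional $Y$ with $Y\le0$ on $\mathcal K$ and $Y\ge0$ on $\mathcal G$. Adding a compactly supported section with $\ell\ge0$ preserves $\mathcal G$, so $Y\ge0$ on such sections. Hence $Y$ is a Radon measure with $f\ge|X|$. Let $\epsilon\to0$, and then let $\chi\uparrow1$ using monotone convergence. ∎

For $(a,b)\in\mathbb R\times\mathbb R^n$, define $v_{a,b}=(h,w)$ near infinity by
$$h=\big(\tfrac{2a}{n-2}r^{2-n}-r^{2-n-q/2}\big)g,\qquad w^{ij}=\partial_iW_j+\partial_jW_i-(\partial_lW_l)\delta_{ij},\qquad W=-\tfrac{n-1}{n-2}\,b\,r^{2-n}.$$
Adding $tv_{a,b}$ changes $(E,P)$ to $(E+ta,P+tb)$. Since $r^{2-n}$ is Euclidean harmonic,
$$Lv_{a,b}=(c\,r^{-n-q/2},0)+O(r^{-n-q})\ \text{ with }c>0,\qquad \mathcal R=O(r^{2-2n}).$$

When $E\ge|P|$, put $y=(1,-P/E)$ if $E>0$. If $E=0$, let $y$ be any vector $(1,b_0)$ with $|b_0|\le1$. In every case, $y\cdot(a,b)<0$ implies that $(E+ta,P+tb)$ has smaller mass for small $t>0$.

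**Proposition 3.** *Let $M$ be asymptotically flat with the DEC and $E\ge|P|$. Let $D\subset\operatorname{Int}M$ be a connected open set containing the end. Suppose there is no $v$ supported in $D$ such that $(g,\pi)+tv$ is asymptotically flat, satisfies the DEC and has smaller mass for all small $t>0$. Then $D$ carries a multiplier with $Y_\infty=y$.*

*Proof.* Fix $(a,b)$ with $y\cdot(a,b)<0$. Let $O$ be a connected open set containing the end, with smooth boundary and $\bar O\subset D$. Let $d$ be a smooth defining function of $O$.

Choose $v_0$ to vanish outside $O$, to equal $(-e^{-1/d}g,0)$ in $O$ near $\partial O$, and to equal $v_{a,b}$ near infinity. The leading term of $L(ug,0)$ is $(-\frac{n-1}2\Delta u,0)$. So near $\partial O$,
$$\ell(Lv_0)\ge cd^{-4}e^{-1/d},\qquad |\mathcal R|\le Cd^{-4}e^{-2/d}.$$

Apply Lemma 2 with $\xi=Lv_0$ and
$$\mathcal K=\{Lv_1+\lambda\Psi_0:\ v_1\in C_c^\infty(O),\ 0\le\lambda\in C_c(O)\}.$$
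In case (i), $v=v_0+v_1$ satisfies $\ell(Lv+\lambda\Psi_0)\ge c|\mathcal R|$ on all of $O$. The identity
$$\Psi(tv)=(1-t\lambda)\Psi_0+t(Lv+\lambda\Psi_0)+t^2\mathcal R \tag{5}$$
then gives the DEC for small $t>0$, contrary to hypothesis.

So (ii) holds. It gives $L^*Y=0$ and $Y\cdot\Psi_0\le0$, while the DEC gives $Y\cdot\Psi_0\ge0$. Thus $Y$ is a multiplier on $O$. Green's formula gives
$$0\ge\int_OY\cdot Lv_0=(n-1)|S^{n-1}|\;Y_\infty\cdot(a,b).$$
Normalize $f_\infty=1$ and let $O$ exhaust $D$. By Lemma 1, a subsequence converges to a multiplier on $D$ with $Y_\infty\cdot(a,b)\le0$.

The limits $Y_\infty$ of normalized multipliers on $D$ form a compact convex subset of $\{1\}\times\mathbb R^n$. If $y$ were not in this set, some $(a,b)$ would be positive on the set and negative on $y$. This contradicts the preceding paragraph. ∎

The variations used here can be taken as regular as the data. So it does not matter which regularity class is imposed on competitors.

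## 3. A divergence identity

For a solution of $L^*Y=0$, put
$$\mathcal E=-df-k(X,\cdot),\qquad \mathcal B_{ij}=\nabla_iX_j+fk_{ij}.$$
The tensor $\mathcal B$ is skew. For a multiplier, let $F=\boldsymbol\nabla\mathbf Y$ in the Killing development. Then $\mathcal E=F(\cdot,\mathbf n)$, and $\mathcal B$ is the tangential part of $F$. Put
$$\hat X=X/f,\qquad \mathsf b=\mathcal B(\cdot,\hat X),\qquad \mathsf V=f\big(\nabla\eta-\langle\nabla\eta,\hat X\rangle\hat X\big).$$

**Lemma 4.** *A multiplier satisfies $\operatorname{div}\mathcal E=0$ and*
$$\operatorname{div}(\mathsf V+4\eta\mathcal E)=-f^{-1}|d\eta|^2-2f\big(|\mathcal B|^2-2|\mathsf b|^2\big). \tag{6}$$
*Both terms on the right are nonpositive. If $Y_\infty$ is null, the flux of $\mathsf V+4\eta\mathcal E$ through large coordinate spheres tends to zero.*

*Proof.* Since $\mathrm{Ric}_{\mathbf g}(\mathbf Y,\cdot)=0$, the two-form $F$ is divergence free. The normal component of this equation is $\operatorname{div}\mathcal E=0$. As in [HH, §2], Bochner's formula gives
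$$\operatorname{div}\mathsf V=f\,\Box\eta=-2f\big(|\mathcal B|^2-2|\mathcal E|^2\big).$$
Also $d\eta=-2f(\mathcal E+\mathsf b)$. Adding $4\langle\mathcal E,d\eta\rangle$ and completing the square gives (6). Since $\mathcal B$ is skew and $|\hat X|\le1$, we have $|\mathcal B|^2\ge2|\mathsf b|^2$.

If $Y_\infty$ is null, then $\eta=O(r^{-q})$ and $F=O(r^{-1-q})$. In the coordinates of (1), the skew matrix $\mathcal F^{ij}=f\sqrt{\det g}\,F^{ij}$ satisfies $\partial_j\mathcal F^{ij}=0$. Therefore
$$\mathsf V^i=-2f(F^{ij}X_j-\eta F^{it})=-2\,\partial_j\big(\mathcal F^{ij}\,X_\infty\!\cdot x\big)+O(r^{-1-2q}).$$
The first term has zero flux by Stokes' theorem. The error term and $\eta\mathcal E$ have flux $O(r^{n-2-2q})$, which tends to zero. ∎

## 4. Proof of Theorem A

We do not prove that admissibility is open. We first find a multiplier outside the set where nearby data have MOTS. We then use that multiplier to construct a smooth MOTS enclosing this set.

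### 4.1. The limit of trapped regions

Attach an open collar to $\partial M$ and extend $(g,k)$ to it. Suppose an outer embedded boundary $\partial U$, possibly $\partial M$, is a MOTS for some data on $M$. Call the complement of $U$ in the enlarged manifold a *trapped region* for those data.

Let $T$ be the set of all limits of points $x_j\in K_j$, where $K_j$ is a trapped region for $(g_j,k_j)$ and $(g_j,k_j)\to(g,k)$ in $C^2_{-q}\times C^1_{-1-q}$. The set $T$ is closed. Large coordinate spheres have $\theta>0$ for all nearby data. By the comparison principle we can therefore fix $R$ with $\theta_{S_R}>0$ such that trapped regions of nearby data lie in $\{r\le R-1\}$.

Let $D$ be the unbounded component of $\operatorname{Int}M\setminus T$, and let $v$ be a variation supported in $D$. Suppose that for some $t_j\to0$ the data $(g,\pi)+t_jv$ have an outer embedded MOTS other than $\partial M$. It must meet $\operatorname{supp}v$, because $(g,\pi)$ is admissible. Then $T$ meets $\operatorname{supp}v$, which is impossible.

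So these variations preserve the no-MOTS condition and the boundary data. By minimality and Proposition 3, **$D$ carries a multiplier $Y$ with $Y_\infty=y$.**

We must show that $D=\operatorname{Int}M$. Assume $T\neq\emptyset$, so that $T$ contains $\partial M$ and the collar. We will use the following property.

> (∗) If a $C^2$ hypersurface $S$ through $p\in T$ has $T$ locally on its closed inner side, then $\theta_S(p)\le0$.

To prove it, take a defining function of $S$ that increases outward and subtract $|x-p|^4$. The resulting function $u$ has a strict local maximum on $T$ at $p$. Choose $K_j\ni x_j\to p$. All limit points of the $K_j$ lie in $T$, so $u|_{K_j}$ has local maxima at points $p_j\to p$. The level set of $u$ through $p_j$ touches a sheet of $\partial K_j$ from outside. It therefore has $\theta(p_j)\le0$ for the data $(g_j,k_j)$. Let $j\to\infty$.

### 4.2. The set $T$ is invisible

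We adapt the classical argument that trapped surfaces cannot be seen from infinity. Call a Lipschitz path $c$ *causal* if $|\dot c+X|\le f$, and *timelike* if the inequality is strict. These conditions say that $(t,c(t))$ is causal or timelike in (1).

**Lemma 5.** *Consider a $C^2$ metric (1) with $f>0$ and $f\ge|X|$. Let $c$, defined on $[0,\tau]$, be a causal path of least duration from a closed set $Q$ to a disjoint $C^2$ hypersurface $S$, arriving from the inner side.*

*Then $(t,c(t))$ is a null pregeodesic, with affine tangent $l=\omega(\mathbf n+e)$, $|e|=1$. We have $e(\tau)=\nu_S$, and $\omega(f-\langle X,e\rangle)$ is a positive constant.*

*For each $\delta>0$ there is a $C^2$ hypersurface $S_0$ through $c(0)$, with normal $e(0)$ and with $Q$ locally on its closed inner side, such that*
$$\omega(0)\,\theta_{S_0}\ge\omega(\tau)(\theta_S-\delta)+\int\mathrm{Ric}_{\mathbf g}(l,l).$$
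*Here the expansions are taken in the slices of (1), at the endpoints of $c$.*

*Proof.* No timelike curve joins $(0,c(0))$ to $\{\tau\}\times S$, since otherwise $S$ could be reached sooner. By the standard focal point theorem [ON, Theorem 10.51], which holds for $C^2$ metrics, the curve is a null geodesic normal to $\{\tau\}\times S$ with no focal point for $t>0$.

The conserved quantity $-\mathbf g(l,\mathbf Y)=\omega(f-\langle X,e\rangle)$ is nonnegative. If it vanished, then $\dot c=fe-X$ would vanish identically. So $\langle\dot c,e\rangle>0$, which gives $e(\tau)=\nu_S$.

Bend $S$ slightly outward to get a hypersurface $S'$, tangent to $S$ at $c(\tau)$, with second fundamental form $A-\frac{\delta}{n-1}g^\top$ there. This strictly increases the index form on fields that do not vanish at $t=\tau$. So $S'$ has no focal point on the closed segment.

The past-directed normal null geodesics from $\{\tau\}\times S'$ near our geodesic therefore cut the slices in hypersurfaces $S_t$. These are $C^1$ with $C^1$ normal $e$, hence $C^2$. The Raychaudhuri equation gives the stated inequality.

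For small $t>0$ the $S_t$ fill the outer side of $S_0$ near $c(0)$. From their points $S$ can be reached in time at most $\tau-t$, so they miss $Q$. ∎

Let $\rho=\operatorname{dist}(\cdot,T)$. Let $\tau(\epsilon)$ be the infimum of the durations of causal paths in $D$ from $\{\rho\le\epsilon\}$ to $S_R$. This is a nonincreasing function, possibly infinite. We claim that
$$\tau(\epsilon)\to\infty\quad\text{as }\epsilon\to0. \tag{7}$$

Suppose instead that it is bounded. It suffices to consider paths in the compact set $D\cap\{\rho\ge\epsilon,\ r\le R\}$, and the condition on $\dot c$ is convex. So a fastest path $c$ exists, and $\rho(c(0))=\epsilon$. Since $\mathrm{Ric}_{\mathbf g}\ge0$, Lemma 5 gives a hypersurface $S_0$ on which $\rho\ge\epsilon$, with
$$\omega(0)\,\theta_{S_0}\ge c_0\,\omega(\tau).$$
Here $c_0>0$ is independent of $\epsilon$.

Let $p\in T$ be nearest to $c(0)$. The geodesic from $p$ to $c(0)$ is a fastest path from $T$ to $S_0$ for the product metric $-dt^2+g$. Apply Lemma 5 to this metric with $\delta=\epsilon$. The geodesic arrives with velocity $e(0)$, and some hypersurface touching $T$ from outside at $p$ has $H\ge H_{S_0}-C\epsilon$. Since $k$ is $C^1$, property (∗) gives $\theta_{S_0}\le C\epsilon$.

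Thus $\omega(\tau)\le C\epsilon\,\omega(0)$. As $Y$ is bounded on $S_R$, the conservation law gives
$$\langle\dot c(0),e(0)\rangle=(f-\langle X,e\rangle)(0)\le C\epsilon .$$
For small $t>0$ we get $\rho(c(t))\le\operatorname{dist}(p,c(t))\le\epsilon+2C\epsilon t$, and so $\tau(\epsilon+2C\epsilon t)\le\tau(\epsilon)-t$. Hence $\tau'(\epsilon)\le-1/(2C\epsilon)$ almost everywhere. This contradicts boundedness and proves (7).

Let $U$ be the set of points of $D$ from which a piecewise $C^1$ timelike path in $D$ reaches $\{r>R\}$. It is open and connected and contains the end.

A *contact point* is a point $p\in\partial U$ together with a small open geodesic ball $B\subset U$ such that $p\in\partial B$. Let $\nu$ be the unit normal at $p$ pointing into $B$. Values of $Y$ and its derivatives at $p$ mean limits from $B$, which exist by Lemma 1. We claim that
$$X=f\nu\quad\text{at every contact point.} \tag{8}$$

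Otherwise $f>\langle X,\nu\rangle$ at $p$. For small $\delta$, the velocity $(1-\delta)f\nu-X$ is then timelike and points into $B$. So a timelike path runs from $p$ to $\{r>R\}$. If $p\in T$, this contradicts (7). If not, then $p\in D$ and hence $p\in U$, which is also a contradiction.

### 4.3. The boundary of $U$ is a MOTS

**Lemma 6.** *Property (8) implies that $\partial U$ is an outer embedded boundary of class $C^{3,\alpha}$ with $A+k^\top=0$.*

*Proof.* **Step 1: two estimates.** At a contact point, extend $\nu$ to a unit vector field. The function $f-\langle X,\nu\rangle$ is nonnegative on $B$ and vanishes at $p$. Hence, at $p$,
$$df-\langle\nabla_{\cdot}X,\nu\rangle=\kappa\,\nu^\flat\quad\text{for some }\kappa\ge0. \tag{9}$$

If $B$ has sufficiently small radius $s$, then at $p$
$$N\le C(\kappa+f/s). \tag{10}$$
If not, there is a sequence with $s\to0$ along which, after normalizing $N=1$, we have $\kappa\to0$ and $f/s\to0$. Rescale the balls to unit size. A subsequence of $Y/s$ converges to a nonzero linear pair $(f_0,X_0)$ with $\nabla X_0$ skew.

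This pair satisfies $f_0\ge|X_0|$ on a ball tangent to $\nu^\perp$ at the origin, and hence on a half-space. So it vanishes on $\nu^\perp$. Skewness gives $X_0=0$, and (9) then gives $f_0=0$. This contradiction proves (10). The same reasoning shows that if $f(p)=0$, then $\nabla X=0$ and $\nabla f=\kappa\nu$ at $p$, with $\kappa>0$.

Next suppose that contact points $p,p'$ are joined through $B\cup B'$ by a path of length $d\le1$. Comparing vectors by parallel transport, we claim that
$$(\kappa+f)(p)\,|\nu-\nu'|\le Cd\,N(p). \tag{11}$$
Put $\Lambda=1+\sup|k|$ and define $\langle\mathsf Au,v\rangle=\langle\nabla_vX,u\rangle+\Lambda f\langle u,v\rangle$. By (4), $\langle\mathsf Au,u\rangle\ge f|u|^2$. By (8) and (9),
$$(\mathsf A+\kappa)\nu=\nabla f+\Lambda X.$$
Both $\mathsf A$ and the right side change by at most $CdN$ along the path. Subtract the equations at $p$ and $p'$ and pair with $\nu-\nu'$. Since
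$$\langle\kappa\nu-\kappa'\nu',\nu-\nu'\rangle=\tfrac12(\kappa+\kappa')|\nu-\nu'|^2,$$
we obtain (11).

**Step 2: nearest points are unique.** Suppose that one ball of small radius $s$ has two contact points $p\neq p'$. Join them by a unit-speed geodesic $c$ in $\bar B$, of length $d$. Convexity of the squared distance from the centre gives
$$\langle\nu,\dot c\rangle\ge\frac d{4s},\qquad\langle\nu',\dot c\rangle\le-\frac d{4s}.$$
Thus $|\nu-\nu'|\ge d/(2s)$, and (11) gives $\kappa\le CsN$.

Integrate $\frac{d}{dt}\langle X,\dot c\rangle=-fk(\dot c,\dot c)$ along $c$ and use (8). This gives
$$f(p)\le Cs\sup_Bf\le Cs\big(f(p)+sN\big),$$
so $f(p)\le Cs^2N$. Now (10) gives $N\le CsN$. Since $N>0$, this is impossible when $s$ is smaller than some fixed $s_1>0$.

**Step 3: $C^{1,1}$ regularity.** We argue as in Federer's theory of positive reach [F]. By Step 2, the distance to $\partial U$ is $C^1$ with unit gradient at points of $U$ where it is less than $s_1$. Its gradient lines exist by Peano's theorem and are minimizing geodesics.

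Fix $s=s_1/2$, and let $\Sigma_s\subset U$ be the compact $C^1$ hypersurface at distance $s$ from $\partial U$. The nearest point map $\Pi:\Sigma_s\to\partial U$ is continuous. The half-open segments $(\Pi(x),x]$ partition $\{x\in U:\operatorname{dist}(x,\partial U)\le s\}$. By compactness, $\Pi$ is onto.

For nearby $x,x'\in\Sigma_s$, the contact points $p=\Pi(x)$ and $p'=\Pi(x')$ are close, and so are their normals. In a chart, the broken line through $p+10|p-p'|\nu$ joins them within $B\cup B'$. If $p=p'$, arbitrarily short paths do so. Since $s$ is now fixed, (10) and (11) give
$$|\nu-\nu'|\le C|p-p'|.$$
In particular $\Pi$ is locally injective. Since $p'\notin B$ and $p\notin B'$, we also get $|\langle\nu,p'-p\rangle|\le C|p-p'|^2$.

Hence $\Pi$, followed by coordinate projection along a fixed normal, is locally injective. By invariance of domain it is open. So the local images of $\Pi$ are graphs over open sets, and the two estimates show that these graphs are $C^{1,1}$. The normal segments form a collar in $U$. Thus $\partial U$ is a $C^{1,1}$ outer embedded boundary, and $Y$ is $C^2$ up to each sheet.

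**Step 4: the second fundamental form.** Work at a point where $\nu$ is differentiable, and let $a,b$ be tangential indices.

If $f>0$, differentiating (8) gives $\nabla_aX_b=fA_{ab}$. By (4), $A=-k^\top$.

If $f=0$, then $X=0$, $\nabla X=0$ and $\nabla f=\kappa\nu$ with $\kappa>0$. By (4), $\nabla^2f=0$ and $\langle\nabla_a\nabla_bX,\nu\rangle=\kappa k_{ab}$. Differentiating (9) gives $-\kappa k_{ab}=\kappa A_{ab}$.

So $A=-k^\top$ almost everywhere. For a graph function $u$, this expresses $D^2u$ as a $C^{1,\alpha}$ function of $(x,u,Du)$. Hence $u\in C^{3,\alpha}$, and $u$ is smooth if the data are. ∎

### 4.4. Conclusion

By Lemma 6 and admissibility, $\partial U=\partial M$. So $U=D=\operatorname{Int}M$, and (2) holds there.

Suppose $E>|P|$. Then $\eta$ has a positive limit at infinity, so $Z$ is compact. If a component of $Z$ missed $\partial M$, it would have a neighbourhood $O\Subset\operatorname{Int}M$ with $\eta>c>0$ on $\partial O$.

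Multiply (6) by $(c-\eta)_+$ and integrate over $O$. The term containing $\mathcal E$ vanishes because $\operatorname{div}\mathcal E=0$. We get
$$0\le\int_{O\cap\{\eta<c\}}\langle\mathsf V,\nabla\eta\rangle\le-\int_O(c-\eta)_+\,f^{-1}|d\eta|^2.$$
So $(c-\eta)_+$ is locally constant on $O$, and hence zero. This contradicts $Z\cap O\ne\emptyset$ and proves Theorem A. ∎

## 5. Proof of Theorem B

Let $\nu$ point into $M$. Write $[\,\cdot\,]$ for the value on $\Sigma$ from $M$ minus the value from $\Omega_0$. Glue using $C^{3,\alpha}$ collars with $\partial_s=\nu$ along $\Sigma=\{s=0\}$; these exist by Whitney extension. Then $g$ is continuous on $\hat M$ and $C^{2,\alpha}$ on each side.

### Step 1: smoothing a corner

Allow variations that are $C^{2,\alpha}\times C^{1,\alpha}$ on each side, with $h$ continuous. Define $\Psi$ on the disjoint union $O=\Omega_0\sqcup M\sqcup\Sigma$, using $(-[H],[\pi]\nu)$ in place of $(\mu,J)$ on the last piece. The matching conditions say that $\Psi_0=0$ there.

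We claim that varied data with $\ell(\Psi)>0$ on all of $O$ have $E\ge|P|$. Following Miao [M], mollify their metric and momentum in $s$ near $\Sigma$, with a kernel $\phi_\epsilon\ge0$ supported in $[-\epsilon,\epsilon]$. On the strip $|s|\le\epsilon$,
$$(\mu,J)=\phi_\epsilon(s)\,|ds|\,(-[H],[\pi]\nu)+O(1),$$
so $\mu-|J|\ge-C$ there. Off the strip, $(\mu,J)$ converges uniformly to its original value.

Now multiply the metric by $1+u(s)$, where $u$ is supported in a fixed collar and equals $-\Lambda s^2$ on the strip. We can arrange that $|u|+|u'|\le C_\Lambda\epsilon$ and $u''\le C_\Lambda\epsilon$ everywhere. For $\Lambda$ large and then $\epsilon$ small, the strict DEC holds. So (PMT) proves the claim.

### Step 2: a multiplier across the corner

Apply Lemma 2 on $O$. Take $\xi=Lv_{a,b}$, with $v_{a,b}$ cut off to the end. Define $\mathcal K$ as before, using all compactly supported variations of Step 1.

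Suppose (ii) holds. By Lemma 1, the measure consists of a $C^{2,\alpha}$ solution on each side, measures on $\partial M$ and $\partial\Omega_0$, and a measure on the extra copy of $\Sigma$. For compactly supported $v$ with $h(\nu,\cdot)=0$ on $\Sigma$, Green's formula is
$$\int_MY\cdot Lv=\int_\Sigma\Big(f\dot H-w(X,\nu)-h(X,\pi\nu)+\tfrac12\big\langle fA+X_\nu\pi^\top-(\partial_\nu f+\pi(X,\nu))\gamma,\,h\big\rangle\Big).$$
Here $\dot H$ is the variation of $H$. On $\Omega_0$ the same formula holds with the opposite sign. We use three kinds of test variation.

- Take $v=(s^2ug,\,sw_1)$ on one side. The Green term and the corner term vanish, while the boundary value of $Lv$ is $(-(n-1)u,\,w_1\nu)$. So the measures on $\partial M$ and $\partial\Omega_0$ vanish.
- Take $v=(sug,\,w_0)$ on one side. This shows that the measure on $\Sigma$ has density equal to the boundary value of $Y$ from that side. So $Y$ is continuous and nonzero.
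- Take $h|_\Sigma$ to be an arbitrary tangential tensor. This gives $f[A]+X_\nu[\pi^\top]-[\partial_\nu f]\gamma=0$.

By the matching conditions, $[A]$ and $[k^\top]$ are traceless, and $[\pi^\top]=[k^\top]-[k_{\nu\nu}]\gamma$. Take the trace and traceless parts of the last identity, and the tangential jump of $\mathcal L_Xg=-2fk$. We obtain
$$[\partial_\nu f+X_\nu k_{\nu\nu}]=0,\qquad f[A]+X_\nu[k^\top]=0,\qquad X_\nu[A]+f[k^\top]=0.$$
Where $X^\top\ne0$ we have $f>|X_\nu|$. Therefore
$$[A]=[k^\top]=0\quad\text{wherever }X^\top\neq0. \tag{12}$$

It follows that $\mathcal E$ is continuous. So is $\mathcal B$: its tangential part is determined by $X^\top$, and
$$\mathcal B(e_a,\nu)=e_a(X_\nu)-A(X^\top,e_a)+fk(e_a,\nu).$$
On each side, $(Y,\mathcal E,\mathcal B)$ determines the first derivatives of $Y$. Hence $N$ never vanishes, and $Y_\infty\ne0$. At a zero of $f$ on $\Sigma$ the one-sided derivatives of $Y$ would agree, and $f\ge|X|$ would force $N=0$. So $f>0$ on $\hat M$. As in Proposition 3, $Y$ is a multiplier on each side and $Y_\infty\cdot(a,b)\le0$.

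For $(a,b)=(1,0)$ this is impossible, so (i) holds. By (5) and Step 1, $E+t\ge|P|$ for small $t>0$. Thus $E\ge|P|$.

From now on assume $E=|P|$. If $y\cdot(a,b)<0$, then Step 1 excludes (i). The separation argument of Proposition 3 gives a pair as above with $Y_\infty=y$. If $E>0$, then $y$ is null. If $E=0$, we choose it to be null.

### Step 3: $\mathbf Y$ is null and parallel

The field $\mathsf V+4\eta\mathcal E$ is continuous across $\Sigma$, because $d\eta=-2f(\mathcal E+\mathsf b)$. Integrate (6) over $\hat M$. By Lemma 4, $\eta\equiv0$ and $|\mathcal B|^2=2|\mathsf b|^2$. With $\beta=\mathsf b/f$, this says that
$$F=\beta\otimes\mathbf Y-\mathbf Y\otimes\beta,\qquad dX^\flat=2\beta\wedge X^\flat,\qquad\beta\perp X.$$
The forms $X^\flat$ and $\beta$ are Lipschitz. By the Lipschitz Frobenius theorem [S], $X^\perp$ is tangent to a foliation with $C^{1,1}$ leaves. The leaves are complete because $\hat M$ is.

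On every leaf, with its intrinsic connection $D$, we claim that
$$d\beta=0,\qquad \operatorname{div}\beta=-2|\beta|^2,\qquad \mathrm{Ric}=2D\beta+2\beta\otimes\beta. \tag{13}$$

First work away from $\Sigma$. The first equation follows from $d(dX^\flat)=0$. The second follows from
$$0=-\operatorname{div}_{\hat M}\mathcal E=\operatorname{div}_{\hat M}(f\beta)=f\operatorname{div}\beta+dX^\flat(\beta,\hat X).$$

For the third, let $v,w$ be tangent to the leaf. Then $\boldsymbol\nabla_v\mathbf Y=\beta(v)\mathbf Y$ and $\boldsymbol\nabla_{\mathbf Y}\mathbf Y=0$. So the spacetime second fundamental form of the leaf takes values in the null line spanned by $\mathbf Y$, and it contributes nothing to the Gauss equation. The Killing identity gives
$$\mathbf R(v,\mathbf Y)w=\boldsymbol\nabla^2_{v,w}\mathbf Y=(D\beta+\beta\otimes\beta)(v,w)\,\mathbf Y .$$
Tracing in a null frame, we find $0=\mathrm{Ric}_{\mathbf g}(v,w)=\mathrm{Ric}(v,w)-2(D\beta+\beta\otimes\beta)(v,w)$.

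Near $\Sigma$, consider the projection of $\nabla$ to the bundle $X^\perp$. Extend an orthonormal frame of $X^\perp|_\Sigma$ to each side as a $C^{2,\alpha}$ orthonormal frame whose connection forms vanish on $\nu$. The tangential components of these forms do not jump, because by (12) either $[A]=0$ or $\nu$ is orthogonal to $X^\perp$. So the connection forms are Lipschitz.

The structure equations along $X^\perp$, and (13), extend by continuity to each closed side. Lipschitz functions have the same derivative almost everywhere on the set where they agree. Hence these equations hold almost everywhere, and weakly, on every leaf.

Write $\beta=d\varphi$ locally. In harmonic coordinates, (13) is an elliptic system for the leaf metric and $\varphi$. The usual bootstrap shows that both are smooth. Bochner's formula then gives
$$\tfrac12\Delta|\beta|^2=|D\beta|^2-\langle\beta,d|\beta|^2\rangle+2|\beta|^4 .$$
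Since $\beta\to0$ at infinity, $|\beta|$ attains its maximum on $\hat M$. Applying this formula on the leaf through a maximum point gives $\beta=0$. So $F=0$.

### Step 4: the leaves are Euclidean

Now $X^\flat$ is closed. Rotate the chart so that $X_\infty=\partial_n$. On the end, $X^\flat=dz$, and $(x',z)=(x^1,\dots,x^{n-1},z)$ is another asymptotically flat chart. For large $c$, the coordinate hyperplane $S_c=\{z=c\}$ is a complete leaf.

The bounded Lipschitz field $X/f^2$ has a complete flow $\Phi_t$. It increases every local primitive of $X^\flat$ by $t$, so it maps leaves to leaves. The orbit of any leaf is open, so by connectedness every leaf has the form $\Phi_t(S_c)$. Since $\Phi_t(S_c)=S_{c+t}$ for $t>0$, the map $\mathbb R\times S_c\to\hat M$ is also injective. It is therefore a homeomorphism.

For fixed $t$, we have $d\Phi_t\to I$ at infinity. Hence each leaf has asymptotic volume ratio $1$. Each leaf is complete and, by (13), Ricci flat. By Bishop–Gromov it is isometric to $\mathbb R^{n-1}$. This proves assertion 1.

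### Step 5: fast decay

Work in the chart $(x',z)$. Put $h=g-\delta$, extended by a cutoff to $\mathbb R^n$, and let $a,b<n$. Let $\psi=\psi_0(x'/R)$, where $\psi_0$ is a cutoff equal to $1$ near the origin.

For large $|z|$, scalar flatness of the leaves reads
$$\partial_a\partial_bh_{ab}-\partial_a\partial_ah_{bb}=\partial_aQ_a+Q,$$
where $Q_a$ has the form $h*\partial h$ and $Q$ has the form $\partial h*\partial h$. Thus $\partial_zQ_a=O(r^{-2q-2})$ and $\partial_zQ=O(r^{-2q-3})$.

Integrate against $|x'|^2\psi\,dx'$, integrate by parts, and differentiate in $z$. The right side becomes $O(|z|^{n-2-2q})$, uniformly in $R$. The left side becomes $-2(n-2)\int\psi\,\partial_zh_{aa}\,dx'$, plus an integral of $\partial_zh$ against a bounded weight that is independent of $z$ and supported where $|x'|\sim R$. Subtracting the values at $z=\pm c$ gives
$$\int\psi\,\partial_zh_{aa}\,dx'\,\Big|_{z=-c}^{z=c}=O(c^{\,n-2-2q})+O(cR^{\,n-3-q}). \tag{14}$$

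Let $\mathsf U_i=\partial_jh_{ij}-\partial_ih_{jj}$. Its divergence is integrable, with integral $2(n-1)|S^{n-1}|E$. Since $\mathsf U_n=\partial_ah_{an}-\partial_zh_{aa}$, integration by parts gives
$$\int_{|z|<c}\psi\,\partial_i\mathsf U_i=-\int\psi\,\partial_zh_{aa}\,dx'\,\Big|_{z=-c}^{z=c}+O(cR^{\,n-3-q}).$$
If $q>n-3$, let $R\to\infty$ and then $c\to\infty$. By (14), $E=0$. This proves assertion 2.

### Step 6: zero energy

If $E=0$, Steps 2 and 3 apply to every null $y$. By linearity we obtain $n+1$ pairs $(f^\alpha,X^\alpha)$ with $\mathcal E=\mathcal B=0$ that are Lorentz orthonormal at infinity. They are parallel, so they are orthonormal everywhere.

Since $\hat M$ is simply connected, $X^\alpha=\nabla u^\alpha$ for functions $u^0,\dots,u^n$. These satisfy
$$g=-(du^0)^2+\sum_{i=1}^n(du^i)^2,\qquad \nabla^2u^\alpha=-f^\alpha k .$$
So $u$ is an isometric immersion into Minkowski space with second fundamental form $k$. Its spatial part is a local diffeomorphism from a complete manifold that does not decrease lengths. It is therefore a covering of $\mathbb R^n$, and hence a bijection. This proves assertion 3. ∎

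## 6. Proof of Theorem C

By [HL, Definition 2], $\sigma$ is *improvable* if $(g,\pi)$ has a $C^{4,\alpha}\times C^{3,\alpha}$ neighbourhood $\mathcal U$ with the following property. For each $V\Subset\operatorname{Int}\Omega$ there are $\epsilon,C>0$ such that, for all data in $\mathcal U$ and all $u\in C^{0,\alpha}_c(V)$ of norm less than $\epsilon$, some variation $v$ raises $\sigma$ by at least $u$. The variation must be compactly supported in $\operatorname{Int}\Omega$ and satisfy $\|v\|_{C^{2,\alpha}}\le C\|u\|_{C^{0,\alpha}}$. The proof below works equally well with $C^{2,\alpha}\times C^{1,\alpha}$ neighbourhoods.

**Suppose that $Y$ solves (3).** By Lemma 1, $Y$ is bounded and $f>0$. Every section $\zeta$ satisfies $Y\cdot\zeta\ge f\ell(\zeta)$, with equality for $\zeta=\Psi_0$.

If $\sigma$ were improvable, take $u=tu_0$ with $0\le u_0\not\equiv0$. Since $\int Y\cdot Lv=0$, we would have
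$$\frac t2\int fu_0\le\int Y\cdot(\Psi(v)-\Psi_0)=O(\|v\|_{C^2}^2)=O(t^2).$$
This is false for small $t>0$.

**Suppose that (3) has no nonzero solution.** Let $d$ be a smooth boundary defining function. By Lemma 1 and compactness, there is also no nonzero solution on $O=\{d>\epsilon_0\}$ for some small $\epsilon_0$. We may assume that $d$ has no critical points in $\{d\le2\epsilon_0\}$.

Apply Lemma 2 on $O$ as in Proposition 3, with $v_0=(-e^{-1/(d-\epsilon_0)}g,0)$ and with $\Psi_0'=(|J|,J)$ in place of $\Psi_0$. Alternative (ii) would give a solution with $f\ge|X|$ and $f|J|+\langle X,J\rangle=0$, and hence a solution of (3).

So (i) holds. Put $m=(d-\epsilon_0)^{-4}e^{-1/(d-\epsilon_0)}$, extended by zero outside $O$. We obtain $v$ and $\lambda\ge0$ with
$$\ell(Lv+\lambda\Psi_0')\ge cm,\qquad |v|_2+\lambda\le Cm,$$
where $|v|_2=|v|+|\nabla v|+|\nabla^2v|$. With a smaller $c$, these inequalities persist when $L$, $\ell$ and $\Psi_0'$ are computed from any data in a small $C^2\times C^1$ neighbourhood $\mathcal U$.

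Given $V$, choose $\epsilon_1<\epsilon_0$ with $\bar V\subset\{d>\epsilon_1\}$. Let $v'=(-e^{-\Lambda/(d-\epsilon_1)}g,0)$, extended by zero. For large $\Lambda$, we have $\ell(Lv')\ge c|v'|_2$ on $\{d\le2\epsilon_0\}$, uniformly over $\mathcal U$. On the rest of $\Omega$, the function $m$ is bounded below. So for small $\delta>0$, the variation $v''=v+\delta v'$ satisfies
$$\ell(Lv''+\lambda\Psi_0')\ge c'(m+|v'|_2)\quad\text{on }\Omega.$$
The right side is positive on $\bar V$, and a fixed multiple of it bounds $|\mathcal R|$. Finally,
$$\Psi(tv'')=(\ell(\Psi_0),0)+(1-t\lambda)\Psi_0'+t(Lv''+\lambda\Psi_0')+t^2\mathcal R .$$
For small $t$, the variation $tv''$ therefore lowers $\sigma$ nowhere and raises it by at least $c''t$ on $V$, uniformly over $\mathcal U$. Take $t=\|u\|_{C^0}/c''$. ∎

## 7. The null set of a multiplier need not be empty

This example is based on the smooth extension of the Curzon metric found by Scott and Szekeres [SS]. The Curzon metric is the static vacuum metric of mass $1$ given by
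$$-e^{-2/r}dt^2+e^{2/r}\Big(e^{-\varrho^2/r^4}(d\varrho^2+dz^2)+\varrho^2d\phi^2\Big),\qquad r^2=\varrho^2+z^2.$$
For $z>0$, put $a=e^{-1/z}$. Define coordinates $x\in\mathbb R^2$ and $v$ by
$$\varrho(\cos\phi,\sin\phi)=ax,\qquad t=v-\int_1^za^{-2}dz-\frac{|x|^2}{2z^2}.$$

Let $\approx$ denote equality up to terms that vanish with all derivatives as $z\downarrow0$, locally uniformly in $x$. The $dt^2$ term, the $dz^2$ term and the remaining terms of the metric are, respectively,
$$\begin{aligned}
&\approx 2\,dv\,dz-2z^{-2}(x\cdot dx)\,dz+\big(-a^{-2}+|x|^2z^{-3}\big)dz^2,\\
&\approx\big(a^{-2}-|x|^2z^{-3}-|x|^2z^{-4}\big)dz^2,\\
&\approx|dx+xz^{-2}dz|^2 .
\end{aligned}$$
Their sum is $2\,dv\,dz+|dx|^2$. So the metric extends smoothly to $z\le0$ as the pp-wave
$$2\,dv\,dz+|dx|^2-\zeta(z)|x|^2dz^2,\qquad 0\le\zeta\in C_c^\infty((-1,0)),\quad \zeta\not\equiv0 .$$
Its Einstein tensor is $2\zeta\,dz^2$.

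The Killing field $\mathbf Y=\partial_v$ is causal and satisfies $\mathrm{Ric}_{\mathbf g}(\mathbf Y,\mathbf Y)=0$. It has $\eta=e^{-2/r}>0$ for $z>0$, and $\eta=0$ for $z\le0$. On a spacelike hypersurface crossing $z=0$, the function $\eta$ thus has an interior minimum without being constant. This contradicts [HH, Theorem 4(2)] as stated.

The hypersurface can be chosen asymptotically flat. Near the axis, take
$$v=\psi(z)+\chi(z)\frac{|x|^2}{2z^2}.$$
Here $\psi'>0$, with $\psi'\le a^{-2}$ for $z>0$, and $\chi=0$ for $z\le\frac12$. Choose $\psi$ and $\chi$ so that the hypersurface is $t=0$ for $z\ge1$. On the axis the metric is $-\eta\,dv^2+2\,dv\,dz+|dx|^2$, so the hypersurface is spacelike nearby.

Let $M$ be the union of $\{t=0,\ r\ge2\}$ and a thin tube in this hypersurface around the axis segment $-1\le z\le2$, with the corners rounded. Then $M$ satisfies the DEC and has $E=1$, $P=0$. By the converse part of [HL, Theorem 6], it carries a multiplier. It is not vacuum.

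I do not claim that $M$ is a minimizer. The example shows that, for positive mass, the existence of a causal multiplier does not by itself imply that the data are vacuum.
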